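\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}

\title{\bf Consistency of CART without Structural Assumptions\\ on the Regression Function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Researchers in many fields use classification and regression trees (CART) to predict
outcomes and to describe subgroups. The algorithm first splits the covariate space
greedily, one coordinate at a time, and then prunes the resulting tree. Unfortunately, a
greedy split cannot detect an interaction that has no marginal effect. The classical
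consistency theorem therefore assumes that the cells of the tree shrink, and later results
replace this assumption with additivity or a sufficient impurity decrease condition. We
show that none of these assumptions is needed. In every fixed dimension, unmodified CART
with cost-complexity pruning is consistent, at a polynomial rate, for every H\"older
regression function. We require only a positive H\"older covariate density and regular,
nondegenerate noise. The reason is that the noise forces the cells to shrink in all
coordinates. To prove this, we construct uniform square-root bands for cumulative sums of
sorted outcomes, anchored at slow points of these sums. The bands bound the gain of the
split that the algorithm selects, so that a neglected coordinate eventually wins. A
counterexample shows that, for trees tuned by their leaf size, H\"older continuity cannot
be weakened to continuity.
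\end{abstract}

\section{Introduction}

Decision trees are among the most widely used tools of applied statistics. Clinical
researchers use them to stratify patients by risk, and social scientists use them to find
groups that respond differently to an intervention (Athey and Imbens, 2016). The standard
algorithm is CART (Breiman et al., 1984), which is also the building block of random
forests.

CART has two steps. First, it sorts the observations in a cell by each covariate, selects
the cut that most reduces the residual sum of squares, and repeats this in both children.
Second, it prunes the tree and predicts by averaging within each leaf. Breiman et al.\
(1984, Chapter~12) prove that such averages are consistent if the leaves contain enough
observations and their diameters tend to zero. Nothing in the algorithm enforces the
second condition. Whether CART is consistent for a general smooth regression function has
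remained an open question.

As a motivating example, let the covariates be uniform on the unit cube, with regression
function $\sin(2\pi x_2)\sin(2\pi x_3)$. Every cut of the cube leaves the same population
mean on both sides. The same is true in every cell obtained by cutting only the first
coordinate. A population version of CART could thus split the first coordinate forever
and never find the interaction. If the sample version does find it, this must be because
of sampling noise.

Turning this observation into a proof raises three difficulties. First, a split driven by
noise tends to remove a thin slice from the end of a cell. By the law of the iterated
logarithm, the best end cut has a gain that diverges with the sample size, whereas a
central cut has a bounded gain. Second, every cell below the root has been selected using
the outcomes, so its observations are not a random sample. Third, the signal in one
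coordinate can dominate the noise in the others over a long range of cell sizes.

In this paper, we prove that the cells of CART nevertheless shrink in {\it every}
coordinate. Outside an event of polynomially small probability, a new observation falls in
a cell that has polynomially small diameter and polynomially many training points
(Theorem~\ref{thm:main}). It follows that CART converges at a polynomial rate for every
H\"older regression function, whether it is tuned by pruning or by a minimum leaf size
(Theorem~\ref{thm:risk}). We do not split the sample, force balanced cuts, or randomize
the coordinates.

Our approach (Section~\ref{sec:method}) builds on an idea of Li and Imai (2023). They sort
units by a score, represent the cumulative sum of the sorted outcomes through a Wiener
process, and bound this sum uniformly over thresholds. The bound then applies to a
threshold chosen from the same data. CART selects its threshold by maximizing such a sum
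against a square-root boundary. As Li and Imai point out, this is a boundary for which no
uniform band exists, because of the law of the iterated logarithm at the origin. We obtain
a square-root band by letting the data choose the origin. A sequence of end cuts must
eventually pass this origin, and the cut that passes it has a bounded gain. At that
moment, a cut in any other coordinate has a fixed positive chance of doing better.

Finally, we return to the motivating example (Section~\ref{sec:example}). We show that a
continuous perturbation can hide the interaction from a tree with a prescribed leaf size,
so that some quantitative smoothness is needed.

\paragraph{Related Literature.}
Our results connect to four lines of research. First, many authors establish consistency
by assuming that the cells shrink (Breiman et al., 1984; Nobel, 1996), or by altering the
algorithm so that they must. The alterations include forced quantile cuts (Gordon and
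Olshen, 1980) and balanced cuts along randomly chosen coordinates (Meinshausen, 2006;
Wager and Athey, 2018). We derive the shrinkage from the original splitting rule.

The closest results keep the splitting rule and restrict the regression function. Scornet,
Biau and Vert (2015) prove consistency for additive models, and Klusowski and Tian (2024)
obtain a logarithmic rate for such models in high dimensions. Chi et al.\ (2022) and
Mazumder and Wang (2023) obtain polynomial rates under a sufficient impurity decrease
condition, which requires that some cut of each cell explain a fixed share of the variance
of the regression function. Our motivating example satisfies neither restriction. To our
knowledge, no earlier result covers all H\"older, or even all infinitely differentiable,
regression functions. Unlike several of these papers, however, we keep the dimension fixed
and require the noise to be nondegenerate.

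Third, a number of papers document failures of greedy trees. Devroye, Gy\"orfi and Lugosi
(1996, Chapter~20) and Biau, Devroye and Lugosi (2008) discuss a distribution whose stripes
divert the splits from a checkerboard. Our counterexample adapts this idea to uniform
covariates and a continuous regression function. Ishwaran (2015) studies the preference
for end cuts, and Cattaneo, Klusowski and Tian (2022) show that it harms pointwise and
uniform accuracy. Tan, Klusowski and Balasubramanian (2024) show that hidden interactions
can require a sample size exponential in the dimension. These findings are compatible with
an integrated error bound in a fixed dimension.

Finally, our bands draw on the theory of induced order statistics (Bhattacharya, 1974) and
on the slow points of Brownian motion discovered by Kahane (1974). We construct slow points
by a recursion familiar from fractal percolation (Chayes, Chayes and Durrett, 1988). What
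is new is their use to control a greedy algorithm.

\section{The Proposed Analysis}
\label{sec:method}

\subsection{Setup and Assumptions}

Suppose that we observe $n$ pairs $(X_l,Y_l)$, where $X_l\in[0,1]^d$ is a vector of
covariates and $Y_l$ is a real outcome. Let $P$ denote the law of $X$, and write
$f(x)=\E(Y\mid X=x)$ and $\varepsilon=Y-f(X)$. We fix an exponent $\beta\in(0,1]$ and
begin with the sampling scheme.

\begin{assumption}[Random Sampling]\label{a:design}
The pairs $(X_l,Y_l)$ are independent and identically distributed. The law $P$ has a
density on $[0,1]^d$ that is $\beta$-H\"older and bounded away from zero.
\end{assumption}

Assumption~\ref{a:design} allows the covariates to be dependent. We next state our only
restriction on the regression function.

\begin{assumption}[Smooth Regression Function]\label{a:f}
The function $f$ is $\beta$-H\"older on $[0,1]^d$.
\end{assumption}

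Assumption~\ref{a:f} permits interactions of every order, and the exponent may be
arbitrarily small. Our last assumption concerns the noise.

\begin{assumption}[Nondegenerate Noise]\label{a:noise}
There are $\sigma_0,\sigma_1>0$ such that, for all $x$,
\[
\E(\varepsilon^2\mid X=x)\geq\sigma_0^2,\qquad
\E\{\exp(\varepsilon^2/\sigma_1^2)\mid X=x\}\leq2 .
\]
Moreover, the law of $Y$ given $X=x$ is continuous in $x$ in total variation.
\end{assumption}

Given Assumption~\ref{a:f}, this holds if $\varepsilon=\sigma(X)\xi$, where $\sigma$ is
positive and continuous and $\xi$ is an independent, centered, sub-Gaussian variable with a
density.

We now describe the algorithm. A rectangle always has sides parallel to the axes. For a
rectangle $B$, let $|B|$ be its volume, $\#B$ the number of observations in it, and
$\bar Y_B$ their mean outcome. A {\it cell} is a node of the tree, and the root is
$[0,1]^d$. A cut divides a cell $Q$ along one coordinate into $B$ and $Q\setminus B$. Its
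{\it gain} is the reduction in the residual sum of squares,
\begin{equation}\label{eq:gain}
\Delta(Q,B)=\frac{\#Q}{\#B\cdot\#(Q\setminus B)}
\Bigl\{\sum_{X_l\in B}(Y_l-\bar Y_Q)\Bigr\}^2 .
\end{equation}
A cut is admissible if both children contain at least $q_n$ observations. The choice
$q_n=1$ imposes no restriction. CART selects an admissible cut with the largest gain, which
we denote by $\Delta(Q)$, and places the threshold midway between the two adjacent
observations. Ties are resolved by a fixed ordering of the pairs (coordinate, number of
observations in the left child). Splitting continues until no admissible cut remains. We
call the resulting tree $\cT_n$.

Throughout, $c$ and $C$ are positive constants whose values may change from line to line.
They depend only on $d$, $\beta$, the law of $(X,Y)$, and constants fixed earlier in the
argument. We take $n$ to be large and set
\begin{equation}\label{eq:gamma}
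N=\log_2n,\qquad \gamma=\frac1{2d}\Bigl(\frac\beta{4d}\Bigr)^d .
\end{equation}
Except in Section~\ref{sec:example}, we assume that $1\leq q_n\leq n^{\gamma/2}$.

\subsection{Constructing Uniform Bands}

To see why uniform bands are relevant, sort the $m$ observations of a cell by one
covariate. Let $\widehat A(p)$ be the sum of the first $mp$ outcomes divided by $m$. Then
Equation~\eqref{eq:gain} equals
\[
\frac{m\{\widehat A(p)-p\widehat A(1)\}^2}{p(1-p)} .
\]
The expression in braces is an endpoint-adjusted curve of the kind studied by Li and Imai
(2023), with the covariate as the score. A band proportional to $\sqrt p$ would bound the
gain of any end cut, however it was selected. We show that such a band holds around
suitably chosen points, simultaneously for all cross-sections of the cell.

For a set $B$, measure the sampling error by
\[
Z(B)=\Bigl|\sum_{X_l\in B}Y_l-n\E(Y\one\{X\in B\})\Bigr|+\bigl|\#B-nP(B)\bigr| .
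\]
Fix a point $x$ and a coordinate $i$. We write rectangles as $I\times R$, where $I$ is the
$i$th side and $R$ is the cross-section. For nonnegative integers $k$ and
$w=(w_j)_{j\neq i}$, define
\[
R(w)=\prod_{j\neq i}[x_j-2^{-w_j},x_j+2^{-w_j}],\qquad
v=\sum_{j\neq i}w_j,\qquad \nu=n2^{-v}.
\]
Given constants $A$ and $L$, we call $t\in\mathbb R$ an {\it anchor} for $(k,w)$ if
\begin{equation}\label{eq:band}
Z(B)\leq A(1+\sqrt{\nu\rho})\quad
\text{for all }0<\rho\leq L2^{-k}\text{ and all rectangles }
B\subset[t-\rho,t+\rho]\times R(w).
\end{equation}
The pair $(k,w)$ is {\it anchored} if there is an anchor on each side of $x_i$ at a
distance in $(2^{-k-1},2^{-k})$.

\begin{proposition}[Uniform Square-root Bands]\label{p:band}
Suppose Assumptions~\ref{a:design}--\ref{a:noise} hold. For all $\epsilon>0$ and $L\geq1$,
there is a constant $A$ such that, for every $x$ and $i$, the following holds with
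probability at least $1-C/n$. Consider any sequence $(k,w(k))$ in which $k$ runs over
consecutive integers, $w(k)$ is coordinatewise nondecreasing, and $k+v(k)\leq N-1$. Then
all but $\epsilon N$ of its members are anchored.
\end{proposition}

The proof is given in Appendix~\ref{app:band}. Proposition~\ref{p:band} holds for all
sequences at once, and so it applies to the sequence of shapes that CART selects.

To describe that sequence, call the cells containing $x$ the {\it path} of $x$. For a cell
$Q$ on the path, let $D_i^{\rm near}\leq D_i^{\rm far}$ be the distances from $x_i$ to the
two ends of the $i$th side of $Q$, and define
\[
z_i(Q)=\lfloor\log_2(1/D_i^{\rm near})\rfloor,\qquad
w_i(Q)=\lfloor\log_2(1/D_i^{\rm far})\rfloor,\qquad
v_i(Q)=\sum_{j\neq i}w_j(Q).
\]
These integers are nondecreasing along the path and satisfy $w_i\leq z_i$. The $i$th side
has length in $(2^{-w_i-1},2^{1-w_i}]$. In the next two propositions, $x$ is uniform on
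$[0,1]^d$ and independent of the sample.

\begin{proposition}[Cells with Bounded Gain]\label{p:quiet}
Under Assumptions~\ref{a:design}--\ref{a:noise}, there are constants $G$ and
$\epsilon_0>0$ such that the following holds with probability at least $1-Cn^{-c}$. There
are a coordinate $i$ and a family of cells on the path of $x$, each satisfying
\[
\Delta(Q)\leq G\qquad\text{and}\qquad z_i(Q)+v_i(Q)\leq(1-\gamma)N,
\]
on which $z_i$ takes at least $\epsilon_0N$ distinct values.
\end{proposition}

The proof is given in Appendix~\ref{app:quiet}. H\"older continuity ensures that the signal
in some coordinate is negligible at a positive fraction of scales. At most of these scales,
the cut that passes an anchor has a bounded gain. Because this cut was selected, every
admissible cut of the same cell has a bounded gain too.

The following result shows that this cannot happen often unless every side of the cell
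keeps shrinking. Call $(Q,k)$ a {\it test} for coordinate $j$ if $Q$ is on the path of $x$
and
\[
\Delta(Q)\leq G,\qquad w_j(Q)\leq k\leq z_j(Q),\qquad k+v_j(Q)\leq(1-\gamma)N .
\]
The {\it type} of the test is the pair $(k,v_j(Q))$.

\begin{proposition}[Competition among Cuts]\label{p:compete}
Suppose Assumptions~\ref{a:design}--\ref{a:noise} hold. For all $G$ and
$\epsilon\in(0,1]$, there is $\epsilon'>0$ such that the following holds with probability
at least $1-Cn^{-c}$. For every $j$ and every family of tests for coordinate $j$ with at
least $\epsilon N$ distinct types, $w_j$ takes at least $\epsilon'N$ distinct values on
the family.
\end{proposition}

The proof is given in Appendix~\ref{app:compete}. It erases the $j$th coordinates of the
observations in a short interval next to $x_j$. Until that interval is cut, the path does
not depend on the erased values. They therefore supply fresh randomness, and each new type
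of test is a new chance for a cut inside the interval to have a gain above $G$.

\subsection{Tree Estimation with a Statistical Performance Guarantee}

Combining the last two propositions gives our main result.

\begin{theorem}[Shrinkage of the Cells]\label{thm:main}
Suppose Assumptions~\ref{a:design}--\ref{a:noise} hold and $1\leq q_n\leq n^{\gamma/2}$.
Let $X\sim P$ be independent of the sample. With probability at least $1-Cn^{-c}$, the
point $X$ lies in a cell $Q$ of $\cT_n$ such that
\[
\operatorname{diam}(Q)\leq Cn^{-c}\qquad\text{and}\qquad |Q|\geq2^{-d}n^{\gamma-1}.
\]
\end{theorem}

The proof is given in Appendix~\ref{app:main}. Theorem~\ref{thm:main} verifies the diameter
condition of Breiman et al.\ (1984). It applies even to coordinates on which $f$ does not
depend.

We now turn to estimation. For a pruned subtree $\cT$ of $\cT_n$, let $\widehat f_\cT$ be
the estimator that averages the outcomes in each leaf. Let $|\cT|$ be the number of leaves
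and ${\rm RSS}(\cT)$ the residual sum of squares. Cost-complexity pruning with penalty
$\alpha$ selects a subtree $\cT_\alpha$ that minimizes ${\rm RSS}(\cT)+\alpha|\cT|$.

\begin{theorem}[Polynomial Consistency of CART]\label{thm:risk}
Under the conditions of Theorem~\ref{thm:main}, the following statements hold with
probability at least $1-Cn^{-c}$.
\begin{enumerate}
\item[(a)] The unpruned tree satisfies
$\int(\widehat f_{\cT_n}-f)^2\,dP\leq C(q_n^{-1}\log n+n^{-c})$.
\item[(b)] For all $\alpha\geq C\log n$, the pruned tree satisfies
$\int(\widehat f_{\cT_\alpha}-f)^2\,dP\leq C\alpha n^{-c}$.
\end{enumerate}
\end{theorem}

The proof is given in Appendix~\ref{app:risk}. In particular, growing the full tree with
$q_n=1$ and pruning it with $\alpha=(\log n)^2$ gives a polynomial rate for every H\"older
function, without knowledge of $\beta$. The bound in part~(b) is simultaneous in $\alpha$,
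so it also covers a penalty chosen from the data within the stated range.

\subsection{Extension to Other Outcomes}

Our assumptions include two other common uses of trees. First, let $Y$ be binary, with a
H\"older success probability that takes values in $(0,1)$. Assumption~\ref{a:noise} then
holds, and the Gini criterion is a constant multiple of Equation~\eqref{eq:gain}. The
excess misclassification risk of $\one\{\widehat f>1/2\}$ is at most
$2\int|\widehat f-f|\,dP$. Hence, a classification tree grown and pruned by the Gini
criterion approaches the Bayes risk at a polynomial rate.

Second, consider an experiment in which each unit independently receives a treatment $T=1$
with probability $e\in(0,1)$. The transformed outcome $TY/e-(1-T)Y/(1-e)$ has conditional
mean equal to the conditional average treatment effect. It satisfies
Assumptions~\ref{a:f} and~\ref{a:noise} whenever both potential outcomes do.
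Theorem~\ref{thm:risk} thus applies to the transformed outcome tree discussed by Athey and
Imbens (2016).

\section{An Analytical Example}
\label{sec:example}

We return to the motivating example. Let $d\geq3$, let $X$ be uniform, and let the noise be
standard normal and independent of $X$. Theorem~\ref{thm:risk} shows that CART recovers
$g(x)=\sin(2\pi x_2)\sin(2\pi x_3)$, although every population gain at the root is zero.
The next result shows that a rough function of the first coordinate can prevent this.

\begin{proposition}[Failure for Continuous Functions]\label{p:fail}
In this setting, let $(\log n)^9\leq q_n=o(n)$. There is a continuous function
$f(x)=g(x)+f_1(x_1)$ such that, along a subsequence,
$\int(\widehat f_{\cT_n}-f)^2\,dP\geq c$ with probability tending to one. If
$q_n=\lceil n^\zeta\rceil$ with $0<\zeta<1$, then $f$ can be chosen to be $\beta$-H\"older
for any given $\beta<\min\{1,\zeta/(2-2\zeta)\}$.
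\end{proposition}

The proof is given in Appendix~\ref{app:fail}. Proposition~\ref{p:fail} shows that
Assumption~\ref{a:f} cannot be replaced by continuity in Theorem~\ref{thm:risk}(a). It also
shows that the upper limit on the leaf size must depend on $\beta$.

\section{Concluding Remarks}

The greedy nature of CART has long been the main obstacle to a general consistency theorem.
We have shown that, with noisy outcomes and a H\"older regression function, the greedy rule
explores every coordinate without further help. The exponent $c$ produced by our proof is
very small, and we do not claim that CART finds hidden interactions quickly at practical
sample sizes. Our results also do not cover noiseless outcomes, trees with a fixed limit on
their depth, or random forests that examine only a subset of the coordinates at each node.
These cases, and the best possible exponent, are natural subjects for future work.

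\section*{References}
{\small
\begin{list}{}{\leftmargin=1.5em \itemindent=-1.5em \itemsep=0pt}
\item Athey, S. and Imbens, G. (2016). Recursive partitioning for heterogeneous causal
effects. {\it Proceedings of the National Academy of Sciences} 113, 7353--7360.
\item Bhattacharya, P. K. (1974). Convergence of sample paths of normalized sums of induced
order statistics. {\it Annals of Statistics} 2, 1034--1039.
\item Biau, G., Devroye, L. and Lugosi, G. (2008). Consistency of random forests and other
averaging classifiers. {\it Journal of Machine Learning Research} 9, 2015--2033.
\item Breiman, L., Friedman, J. H., Olshen, R. A. and Stone, C. J. (1984).
{\it Classification and Regression Trees}. Wadsworth.
\item Cairoli, R. (1970). Une in\'egalit\'e pour martingales \`a indices mult%
iples et ses applications. {\it S\'eminaire de Probabilit\'es IV}, 1--27.
\item Cattaneo, M. D., Klusowski, J. M. and Tian, P. M. (2022). On the pointwise behavior
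of recursive partitioning and its implications for heterogeneous causal effect estimation.
Preprint.
\item Chayes, J. T., Chayes, L. and Durrett, R. (1988). Connectivity properties of
Mandelbrot's percolation process. {\it Probability Theory and Related Fields} 77, 307--324.
\item Chi, C.-M., Vossler, P., Fan, Y. and Lv, J. (2022). Asymptotic properties of
high-dimensional random forests. {\it Annals of Statistics} 50, 3415--3438.
\item Devroye, L., Gy\"orfi, L. and Lugosi, G. (1996). {\it A Probabilistic Theory of
Pattern Recognition}. Springer.
\item Gey, S. and N\'ed\'elec, E. (2005). Model selection for CART regression trees.
{\it IEEE Transactions on Information Theory} 51, 658--670.
\item Gordon, L. and Olshen, R. A. (1980). Consistent nonparametric regression from
recursive partitioning schemes. {\it Journal of Multivariate Analysis} 10, 611--627.
\item Ishwaran, H. (2015). The effect of splitting on random forests. {\it Machine
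Learning} 99, 75--118.
\item Kahane, J.-P. (1974). Sur l'irr\'egularit\'e locale du mouvement brownien.
{\it Comptes Rendus de l'Acad\'emie des Sciences, Paris} 278, 331--333.
\item Klusowski, J. M. and Tian, P. M. (2024). Large scale prediction with decision trees.
{\it Journal of the American Statistical Association} 119, 525--537.
\item Li, M. L. and Imai, K. (2023). Statistical performance guarantee for subgroup
identification with generic machine learning. arXiv:2310.07973, revised November 2026.
\item Mazumder, R. and Wang, H. (2023). On the convergence of CART under sufficient
impurity decrease condition. {\it Advances in Neural Information Processing Systems} 36.
\item Meinshausen, N. (2006). Quantile regression forests. {\it Journal of Machine Learning
Research} 7, 983--999.
\item Nobel, A. (1996). Histogram regression estimation using data-dependent partitions.
{\it Annals of Statistics} 24, 1084--1105.
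\item Scornet, E., Biau, G. and Vert, J.-P. (2015). Consistency of random forests.
{\it Annals of Statistics} 43, 1716--1741.
\item Tan, Y. S., Klusowski, J. M. and Balasubramanian, K. (2024).
Statistical-computational trade-offs for recursive adaptive partitioning estimators.
Preprint.
\item Wager, S. and Athey, S. (2018). Estimation and inference of heterogeneous treatment
effects using random forests. {\it Journal of the American Statistical Association} 113,
1228--1242.
\end{list}}

\clearpage
\appendix
\setcounter{equation}{0}
\renewcommand{\theequation}{S\arabic{equation}}
\renewcommand{\thesection}{S\arabic{section}}
\renewcommand{\thelemma}{S\arabic{lemma}}
\begin{center}\LARGE\bf Supplementary Appendix\end{center}

\section{Proof of Proposition~\ref{p:band}}
\label{app:band}

We first let the sample size be Poisson with mean $n$, keeping the same centering in $Z$.
The observations in disjoint sets are then independent. For a Borel set $S$, let
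$\|Z\|_S$ be the supremum of $Z(B\cap S)$ over all rectangles $B$.

\begin{lemma}[Maximal Inequality]\label{l:max}
For every $C_0$ there is $\lambda>0$ such that, under Poisson sampling,
$\E\exp(\lambda\|Z\|_S/\sqrt m)\leq2$ whenever $m\geq1$ and $nP(S)\leq C_0m$.
\end{lemma}
\begin{proof}
Let $M(S)$ be either of the two centered sums in the definition of $Z(S)$. It is a centered
compound Poisson variable, and so $\log\E e^{tM(S)}\leq Ct^2nP(S)$ for $|t|\leq1$. Taking
$t=\pm m^{-1/2}$ gives $\E|M(S)/\sqrt m|^p\leq Cp!$ for every positive integer $p$.

The process $y\mapsto M([0,y]\cap S)$ on $[0,1]^d$ is centered and has independent
increments. For such a process, the inequality of Cairoli (1970) states that
\[
\E\sup_y|M([0,y]\cap S)|^p\leq\Bigl(\frac p{p-1}\Bigr)^{dp}\E|M(S)|^p,\qquad p>1.
\]
The constant is at most $4^d$ for $p\geq2$. The increment over any rectangle is a signed
sum of $2^d$ values of this process. Hence $\E(\|Z\|_S/\sqrt m)^p\leq C^pp!$, and summing
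the exponential series proves the claim.
\end{proof}

\begin{lemma}[Slow Points]\label{l:slow}
For every $\delta\in(0,1/4]$ there is $A_0$ with the following property. Let $I$ be an
interval with $\nu|I|\geq1$. Under Poisson sampling, there is an event of probability at
least $1-2\delta$, determined by the observations in $I\times R(w)$, on which some $t$ in
the middle half of $I$ satisfies
\[
\|Z\|_{[t-\rho,t+\rho]\times R(w)}\leq4A_0(1+\sqrt{\nu\rho})
\qquad\text{for all }0<\rho\leq|I|/4 .
\]
\end{lemma}
\begin{proof}
Divide $I$ repeatedly into quarters until the intervals $I'$ satisfy $1\leq\nu|I'|<4$. Call
these last intervals terminal. We call an interval $I'$ good if
\begin{equation}\label{eq:good}
\|Z\|_{I'\times R(w)}\leq A_0\sqrt{\nu|I'|}
\end{equation}
and, unless $I'$ is terminal, at least one of its two middle quarters is good. By
Lemma~\ref{l:max}, we can choose $A_0$ so that Equation~\eqref{eq:good} fails with
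probability at most $\delta$. The two middle quarters are good or not independently. Since
$\delta+(2\delta)^2\leq2\delta$, induction from the terminal intervals shows that every
interval is good with probability at least $1-2\delta$.

If $I$ is good, follow a chain of good middle quarters to a terminal interval, and let $t$
be its midpoint. Then $t$ lies in the middle half of every interval in the chain. Given
$\rho\leq|I|/4$, take the shortest interval in the chain with length at least $4\rho$. It
contains $[t-\rho,t+\rho]$, and it is either terminal or shorter than $16\rho$.
Equation~\eqref{eq:good} gives the result.
\end{proof}

We now prove the proposition.

\begin{proof}
Fix one sequence $(k,w(k))$ and put $m_k=n2^{-k-v(k)}\geq2$. We treat small and large
values of $\rho$ separately.

Apply Lemma~\ref{l:slow} to the two intervals at distance $(2^{-k-1},2^{-k})$ from $x_i$,
with cross-section $R(w(k))$. These intervals are disjoint for different $k$. Thus, the
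probability that the lemma fails for more than $\epsilon N/2$ values of $k$ is at most
$2^{N+1}(4\delta)^{\epsilon N/2}$. This is at most $n^{-2d-2}$ when $\delta$ is small. For
every other $k$, we have a point on each side of $x_i$ that satisfies
Equation~\eqref{eq:band} for $\rho\leq2^{-k-3}$.

For larger $\rho$, define the nested rectangles
\[
D_k=[x_i-(L+1)2^{-k},\,x_i+(L+1)2^{-k}]\times R(w(k)),
\]
with $D_k=\emptyset$ after the sequence ends. The variables
$\xi_k=\|Z\|_{D_k\setminus D_{k+1}}/\sqrt{m_k}$ are independent, and
$\E e^{\lambda\xi_k}\leq2$ by Lemma~\ref{l:max}. Hence $\sum_k\xi_k\leq A_1N$ outside an
event of probability $n^{-2d-2}$, provided that $A_1$ is large. Since
$m_{k+1}\leq m_k/2$,
\[
\sum_k\frac{\|Z\|_{D_k}}{\sqrt{m_k}}
\leq\sum_k\sum_{k'\geq k}2^{-(k'-k)/2}\xi_{k'}\leq4A_1N .
\]
It follows that $\|Z\|_{D_k}\leq(8A_1/\epsilon)\sqrt{m_k}$ for all but $\epsilon N/2$
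values of $k$. For $2^{-k-3}\leq\rho\leq L2^{-k}$, the rectangles in
Equation~\eqref{eq:band} lie in $D_k$, and $m_k\leq8\nu\rho$. Both points are therefore
anchors with $A=4A_0+24A_1/\epsilon$.

Finally, there are at most $(N+1)^24^{(d-1)(N+1)}\leq Cn^{2d}$ sequences. We take a union
bound and condition on the Poisson sample size being $n$, an event of probability at least
$c/\sqrt n$.
\end{proof}

\section{Proof of Proposition~\ref{p:quiet}}
\label{app:quiet}

From now on, the sample size is fixed. We begin with a standard uniform bound.

\begin{lemma}[Regular Samples]\label{l:reg}
Let $\phi(X,Y)$ satisfy $|\phi|\leq1+Y^2$. With probability at least $1-Cn^{-2}$, we have
$\max_l|Y_l|\leq\log n$ and, for all rectangles $B$,
\[
\Bigl|\sum_{X_l\in B}\phi(X_l,Y_l)-n\E(\phi\one\{X\in B\})\Bigr|
\leq(\log n)^4\{1+\sqrt{nP(B)}\}.
\]
\end{lemma}
\begin{proof}
The probability that $|Y|>\log n$, and the contribution of this event to the expectation,
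are smaller than any power of $n$. We may therefore truncate $\phi$ at $1+(\log n)^2$.
Apply Bernstein's inequality to the positive and negative parts of $\phi$ on each of the
$Cn^{2d}$ rectangles with corners on the grid of mesh $1/n$. This gives the bound with
$C(\log n)^3$ in place of $(\log n)^4$. Every rectangle lies between two grid rectangles
whose probabilities differ by at most $C/n$, which completes the proof.
\end{proof}

We call the sample {\it regular} if the conclusion holds for $\phi=1$ and $\phi=Y$. In a
regular sample, $\#B=\{1+o(1)\}nP(B)$ uniformly over rectangles for which $\#B$ or $nP(B)$
is at least $(\log n)^9$.

For a coordinate $i$ and an integer $k$, let $Q_k$ be the last cell on the path of $x$ with
$z_i<k$. We refer to $k$ as a level. The next lemma finds many levels at which the signal
in coordinate $i$ is negligible.

\begin{lemma}[Levels with Negligible Signal]\label{l:clean}
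With probability at least $1-Cn^{-\gamma}\log n$, there are a coordinate $i$ and a set
$\mathcal K$ of at least $\gamma N-1$ consecutive levels with the following property. For
each $k\in\mathcal K$, the cell $Q_k$ exists, $Q_{k+1}$ is not a leaf, and
\begin{equation}\label{eq:clean}
N-2\beta k\leq k+v_i(Q_k)\leq k+v_i(Q_{k+1})\leq(1-\gamma)N .
\end{equation}
\end{lemma}
\begin{proof}
For an integer $0\leq s\leq N$, call the first cell on the path with volume at most
$2^{-s}$ a checkpoint, if there is one. As $x$ varies, the checkpoints for a given $s$ form
a collection of disjoint rectangles determined by the sample. The probability that $x$ is
within a fraction $2n^{-\gamma}$ of a side length from a face of one of its checkpoints is
therefore at most $4d(N+1)n^{-\gamma}$. Outside this event,
\begin{equation}\label{eq:interior}
z_j\leq w_j+\gamma N\quad\text{for every $j$ at every checkpoint.}
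\end{equation}
We assume this and that the sample is regular.

A cell with $\sum_jw_j\leq(1-\gamma)N$ has at least $cn^\gamma\geq2q_n$ observations, and
so it is split. Let $Q^*$ be the first cell on the path with $\sum_jw_j>(1-\gamma)N$. It
differs from its parent in only one coordinate. We can thus choose integers $W_j$ such that
\[
w_j(\text{parent of }Q^*)\leq W_j\leq w_j(Q^*),\qquad
\sum_jW_j=\lfloor(1-\gamma)N\rfloor .
\]

Put $\Lambda=4d/\beta$ and $\theta_r=\Lambda^{-r}/(2d)$, so that $\gamma=\theta_d$. The
largest $W_j$ is at least $\theta_0N$. Hence one of the $d$ intervals
$[\theta_{r+1}N,\theta_rN)$, $0\leq r<d$, contains no $W_j$. Write $\theta=\theta_r$ for
this interval, and note that $\gamma\leq\theta/\Lambda$. Call $j$ large if
$W_j\geq\theta N$. Every other coordinate has $W_j<\theta N/\Lambda$.

Let $Q'$ be the last cell on the path at which some large coordinate $i$ has
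$w_i<W_i-2\gamma N$. The root has this property and $Q^*$ does not, so $Q'$ is a strict
ancestor of $Q^*$. A split changes only one coordinate, and hence
$w_j(Q')\geq W_j-2\gamma N$ for every other large $j$. Let $Q''$ be the checkpoint for
$s=\lfloor\log_2(1/|Q'|)\rfloor$. It contains $Q'$ and has at most twice its volume.
Therefore, $w_j(Q'')\geq w_j(Q')-2$ for all $j$. By Equation~\eqref{eq:interior}, we also
have $z_i(Q'')<W_i-\gamma N$.

Let $\mathcal K$ be the set of integers in $[W_i-\gamma N,W_i)$, and take
$k\in\mathcal K$. Since $z_i(Q'')<k$, the cell $Q_k$ exists and is contained in $Q''$.
Since $z_i(Q^*)\geq W_i\geq k+1$, the cell $Q_{k+1}$ is a strict ancestor of $Q^*$. This
gives $k+v_i(Q_{k+1})\leq\sum_jW_j$, which is the upper bound in
Equation~\eqref{eq:clean}. For the lower bound,
\[
k+v_i(Q_k)\geq\sum_{j\text{ large}}(W_j-2\gamma N-2)
\geq N-(3d+1)\frac{\theta N}\Lambda-2d-1,
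\]
whereas $2\beta k\geq2\beta(\theta-\gamma)N\geq(8d-2)\theta N/\Lambda$. The result follows
because $8d-2>3d+1$.
\end{proof}

Given a positive integer $b$, we say that level $k$ is {\it skipped} in coordinate $i$ if
$Q_k$ exists, is not a leaf, and has $z_i(Q_k)<k-b$. This happens only when a cut falls
unusually close to $x$.

\begin{lemma}[Skipped Levels]\label{l:skip}
For every $\epsilon>0$ and all sufficiently large $b$, the probability that more than
$\epsilon N$ levels $k\leq N$ are skipped in coordinate $i$ is at most $n^{-\epsilon/2}$.
\end{lemma}
\begin{proof}
Condition on the sample and on all coordinates of $x$ except $x_i$. Consider the cuts in
coordinate $i$ of the cells that meet the resulting line. Call such a cut $k$-wide if the
$i$th sides of both children are longer than $2^{b-k-1}$. The thresholds of two $k$-wide
cuts are more than $2^{b-k-1}$ apart, because the two cells are either nested or have
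$i$th sides with disjoint interiors.

Suppose that level $k$ is skipped, which requires $k>b$. Then $x_i$ is more than $2^{b-k}$
from both ends of the side of $Q_k$, and it is within $2^{-k}$ of the threshold that splits
$Q_k$. Hence this cut is $k$-wide. At most four $k$-wide thresholds lie within $2^{-k}$ of
a given dyadic interval of length $2^{b-k}$. Among the $2^b$ dyadic subintervals of length
$2^{-k}$, at most $12$ can therefore contain a point for which level $k$ is skipped.

Conditioning successively on the binary digits of $x_i$, we see that $r$ given levels with
gaps of at least $b$ are all skipped with probability at most $(12\cdot2^{-b})^r$. If more
than $\epsilon N$ levels are skipped, then $r=\lceil\epsilon N/b\rceil$ of them have such
gaps. There are at most $(eb/\epsilon)^r$ ways to choose them. For large $b$, the total
probability is at most $2^{-br/2}\leq n^{-\epsilon/2}$.
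\end{proof}

We next apply the band to the selected cut.

\begin{lemma}[Gain at an Anchor]\label{l:gain}
There is a constant $K\geq1$, depending only on the bounds for the covariate density, with
the following property. Fix $b$ and $A$, and set $L=K2^{b+2}$. Suppose that the sample is
regular and that level $k$ satisfies the conclusion of Lemma~\ref{l:clean}. Suppose also
that $k$ is not skipped, that $v_i(Q_{k+1})\leq v_i(Q_k)+b$, and that
$(k,(w_j(Q_k))_{j\neq i})$ is anchored. Then some cell $Q$ on the path with
$Q_{k+1}\subset Q\subset Q_k$ has $\Delta(Q)\leq G$, where $G$ does not depend on $n$ or
$k$.
\end{lemma}
\begin{proof}
Let $t^-<x_i<t^+$ be the anchors. The $i$th side of $Q_k$ contains both of them, but that
of the child of $Q_{k+1}$ on the path does not. Let $Q$ be the first cell on the path from
$Q_k$ onward that is split in coordinate $i$ at a threshold in $(t^-,t^+)$. Then
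$Q_{k+1}\subset Q\subset Q_k$, and the closed $i$th side of each child of $Q$ contains an
anchor.

Let $B=I\times R$ be the child with the shorter $i$th side, and let $t\in\bar I$ be its
anchor. Since level $k$ is not skipped,
\[
|I|\leq2^{b-k}+2^{-k}\leq H,\qquad\text{where }H=2^{b+1-k}.
\]
Write $\nu=n2^{-v_i(Q_k)}$. The cross-section $R$ is contained in the one that appears in
Equation~\eqref{eq:band}, and $n|R|\geq2^{-d-b}\nu$. Equation~\eqref{eq:clean} gives
\begin{equation}\label{eq:nu}
\nu2^{-k}\geq n^\gamma,\qquad \nu2^{-(1+2\beta)k}\leq1 .
\end{equation}

We compare $B$ with a longer piece $B^*=I^*\times R$. If the $i$th side of $Q$ has length
at most $2KH$, let $I^*$ be the whole side. Otherwise, let $I^*$ be the segment of length
$KH$ that starts at the same end of the side as $I$. Put $\mu=\E(Y\mid X\in B^*)$. We claim
that, for a constant $A'$,
\begin{equation}\label{eq:piece}
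\Bigl|\sum_{X_l\in B'}(Y_l-\mu)\Bigr|\leq A'\sqrt{\#B'}
\qquad\text{for }B'\in\{B,B^*\}.
\end{equation}
To see this, let $\rho\leq2KH=L2^{-k}$ be the length of the $i$th side of $B'$. This side
lies in $[t-\rho,t+\rho]$, so $Z(B')\leq A(1+\sqrt{\nu\rho})$. By
Assumptions~\ref{a:design} and~\ref{a:f}, the mean of $Y$ on the slice $\{y\}\times R$ is
$\beta$-H\"older in $y$, uniformly in $R$. Hence
$|\E(Y\mid X\in B')-\mu|\leq C2^{-\beta k}$. Using Equation~\eqref{eq:nu}, the left side of
Equation~\eqref{eq:piece} is at most
\[
CZ(B')+C\nu\rho2^{-\beta k}\leq C(1+\sqrt{\nu\rho}).
\]
We also have $\#B'\geq1$ and $\#B'\geq c\nu\rho-A(1+\sqrt{\nu\rho})$. Together these give
$1+\nu\rho\leq C\,\#B'$, which proves the claim.

The other child of $Q$ has at least half of its volume. By regularity,
$\#Q/\#(Q\setminus B)\leq\kappa^2$, where $\kappa$ depends only on the density bounds. With
$\delta=|\mu-\bar Y_Q|$, Equations~\eqref{eq:gain} and~\eqref{eq:piece} yield
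\begin{equation}\label{eq:upper}
\Delta(Q)^{1/2}\leq\kappa\bigl(A'+\delta\sqrt{\#B}\bigr).
\end{equation}
If $B^*=Q$, Equation~\eqref{eq:piece} gives $\delta\sqrt{\#Q}\leq A'$, and so
$\Delta(Q)^{1/2}\leq2\kappa A'$.

Otherwise, $B^*$ and its complement in $Q$ each contain at least $cn^\gamma$ observations,
so they define an admissible cut. Since $B$ lies in a segment of length $H$, regularity
gives $\#B^*\geq4\kappa^2\,\#B$ once $K$ is large in terms of the density bounds. The
selected cut is at least as good as this one, and hence
\[
\delta\sqrt{\#B^*}-A'\leq\Delta(Q)^{1/2}\leq\kappa A'+\tfrac12\delta\sqrt{\#B^*}.
\]
This implies $\Delta(Q)^{1/2}\leq(2\kappa+1)A'$.
\end{proof}

We now combine these lemmas.

\begin{proof}
Set $\epsilon=\gamma/8$, and choose $b\geq1/\epsilon$ large enough for Lemma~\ref{l:skip}.
Take $L$ from Lemma~\ref{l:gain} and then $A$ from Proposition~\ref{p:band}. With
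probability at least $1-Cn^{-c}$, the sample is regular, the conclusion of
Lemma~\ref{l:clean} holds, and the bounds of Proposition~\ref{p:band} and
Lemma~\ref{l:skip} hold for every coordinate.

Take $i$ and $\mathcal K$ from Lemma~\ref{l:clean}. At most $\epsilon N$ levels in
$\mathcal K$ are skipped, and at most $\epsilon N$ are not anchored. The increments
$v_i(Q_{k+1})-v_i(Q_k)$ are nonnegative and sum to at most $N$, so at most $\epsilon N$ of
them exceed $b$. Lemma~\ref{l:gain} thus applies to at least $\gamma N/2$ levels. The cell
it provides for level $k$ has $k-b\leq z_i\leq k$, and it has $z_i+v_i\leq(1-\gamma)N$ by
Equation~\eqref{eq:clean}. Each value of $z_i$ arises from at most $b+1$ levels. The
proposition follows with $\epsilon_0=\gamma/(2b+2)$.
\end{proof}

\section{Proof of Proposition~\ref{p:compete}}
\label{app:compete}

We condition on $x$ and fix the coordinate $j$. Rectangles are now written with the $j$th
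side first. For an integer $k_0\geq2$ to be chosen, let
\[
J_k=(x_j,\,x_j+2^{-k-k_0}],\qquad k=0,1,\ldots
\]
We only use values of $k$ for which $J_k\subset[0,1]$. Let $\cF_k$ be generated by the
sample after each value $X_{lj}\in J_k$ has been replaced by the information that it lies
in $J_k$. These $\sigma$-fields increase with $k$. For observations with $X_{lj}\in J_k$,
the indicators $\eta_l=\one\{X_{lj}\in J_{k+1}\}$ are $\cF_{k+1}$-measurable. Given
$\cF_k$, they are independent. Their success probabilities $p_l$ are a fixed function of
$Y_l$ and the other coordinates of $X_l$.

\begin{lemma}[Conditional Variance]\label{l:var}
If $k_0$ is sufficiently large, then for each $k\leq N$ there is an event
$\Omega_k\in\cF_k$ of probability at least $1-Cn^{-2}$ on which $\max_l|Y_l|\leq\log n$ and
the following holds. Let $R'\subset R\subset[0,1]^{d-1}$ be rectangles, with $R'$ possibly
empty, such that $|R'|\leq|R|/2$ and $m=n2^{-k}|R|\geq2^{-d}n^\gamma$. Then
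\[
\inf_{y\in\mathbb R}\sum_{X_l\in J_k\times(R\setminus R')}p_l(1-p_l)(Y_l-y)^2\geq cm .
\]
\end{lemma}
\begin{proof}
Condition on $X_j\in J_k$ and on the other coordinates. Let $P'$ and $P''$ be the laws of
$Y$ given that $X_j$ lies in the left and right halves of $J_k$, and let $\omega$ be the
probability of the left half. By Assumption~\ref{a:design}, $\omega$ is bounded away from
zero and one. Bayes' rule gives, for every $\varphi\geq0$,
\[
\E\{p(1-p)\varphi(Y)\}
=\int\varphi\,\frac{\omega(1-\omega)\,dP'\,dP''}{\omega\,dP'+(1-\omega)\,dP''}
\geq\omega(1-\omega)\int\varphi\,d(P'\wedge P'').
\]
By uniform continuity in Assumption~\ref{a:noise}, the total variation distance $\delta$
between $P'$ and $P''$ is uniformly small when $k_0$ is large. If $\mu'$ is the mean of
$P'$, the Cauchy--Schwarz inequality gives
\[
\int(Y-y)^2\,d(P'\wedge P'')
\geq\sigma_0^2+(\mu'-y)^2-C\sqrt\delta\,\{1+(\mu'-y)^2\}\geq\sigma_0^2/2
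\]
for all $y$. The measure $P'\wedge P''$ also has mass at least $1/2$.

Let $S_a=\sum p_l(1-p_l)Y_l^a$ for $a=0,1,2$, where the sum is over
$J_k\times(R\setminus R')$. The infimum in the lemma equals $S_2-S_1^2/S_0$. The preceding
bounds show that $\E S_0\geq cm$ and $\E S_2-(\E S_1)^2/\E S_0\geq cm$, while
$|\E S_a|\leq Cm$. Lemma~\ref{l:reg}, applied to $J_k\times R$ and $J_k\times R'$, gives
$S_a=\E S_a+o(m)$ uniformly. The event in the lemma does not involve the erased values, and
so it belongs to $\cF_k$.
\end{proof}

We now prove the proposition.

\begin{proof}
Suppose that the sample is regular and that some family violates the conclusion. By
symmetry and the pigeonhole principle, we may pass to a subfamily with at least
$M=\lceil\epsilon N/(4d)\rceil$ types in which the farther end of the $j$th side is always
to the right of $x_j$, and $v_j$ lies in a single residue class modulo $2d$. Let
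$\mathcal H\subset\{0,\ldots,\lfloor N\rfloor\}$ be the set of values of $w_j$ on the
subfamily, so that $|\mathcal H|<\epsilon'N$. For $h\in\mathcal H$, let $h^+$ be the next
element of $\mathcal H$, with $h^+=\infty$ if there is none.

We first define a path that does not use the erased values. Starting at the root, the
$h$-restricted path applies the CART rule but disallows every cut in coordinate $j$ that
separates two observations in $J_h$. After a cut in another coordinate, it moves to the
child containing $x$. After a cut in coordinate $j$, it moves to the child containing the
observations in $J_h$. It stops if there are no such observations or no allowed cuts. For
each node, we record its set $\cS$ of observations, its cross-section $R$, and its largest
allowed gain, taken to be zero if no cut is allowed. The gain of a cut and its place in the
tie-breaking order depend only on its coordinate and on which observations fall on each
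side. Thus, these records are $\cF_h$-measurable. The value of $v_j$ is determined by $R$
and $x$.

For a node and a level $k$, write $m=n2^{-k}|R|$. Fix $C_2$ such that, in a regular sample,
the product of an interval of length $2^{-k}$ and $R$ contains at most $C_2m$ observations
whenever $m\geq2^{-d}n^\gamma$. Call a node of the $h$-restricted path, together with a
level $k\in[h,h^+)$, a {\it candidate} if
\begin{itemize}
\item its largest allowed gain is at most $G$;
\item $v_j$ lies in the chosen residue class and $k+v_j\leq(1-\gamma)N$; and
\item at most $C_2m$ observations in $\cS$ have $X_{lj}\leq x_j$.
\end{itemize}
Every candidate has $m\geq2^{-d}n^\gamma$. For each type $(k,v_j)$, keep only the first
candidate along the path. List the remaining candidates in the order of their nodes, and by
level within a node. This list is $\cF_h$-measurable. We say that a candidate
{\it passes} if
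\begin{equation}\label{eq:pass}
\Bigl\{\sum_{l\in\cS:\ X_{lj}\leq x_j+2^{-k-k_0-1}}(Y_l-\bar Y_\cS)\Bigr\}^2\leq2C_2Gm,
\end{equation}
where $\bar Y_\cS$ is the mean outcome in $\cS$.

We next show that many candidates pass. Let $(Q,k)$ be a test in the subfamily, and take
$h\in\mathcal H$ with $h\leq k<h^+$. Since $w_j(Q)\in\mathcal H$ and $w_j(Q)\leq k$, we
have $w_j(Q)\leq h$. The $j$th side of $Q$ therefore contains $J_h$, and by regularity $Q$
has observations in $J_h$. Consequently, the cuts at all strict ancestors of $Q$ are
allowed, and the $h$-restricted path agrees with the true path up to $Q$. The left end of
the side of $Q$ is within $2^{-z_j(Q)}\leq2^{-k}$ of $x_j$, so $(Q,k)$ is a candidate.

Now consider any listed candidate whose node is $Q$ or an ancestor of $Q$. The true gain at
that node is at most $G$. This holds at $Q$ by the definition of a test, and at a strict
ancestor because the true and restricted gains agree. The cut at the midpoint of the
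candidate's interval $J_k$ is admissible, since each half of $J_k\times R$ contains at
least $cm\geq q_n$ observations. Its left child has at most $2C_2m$ observations. By
Equation~\eqref{eq:gain}, the candidate passes. We conclude that there are nonnegative
integers $(M_h)_{h\in\mathcal H}$ with sum $M$ such that
\begin{equation}\label{eq:event}
\text{for every $h\in\mathcal H$, the first $M_h$ listed candidates exist and pass.}
\end{equation}

It remains to bound the probability of Equation~\eqref{eq:event} for a fixed residue class,
a fixed set $\mathcal H$, and fixed integers $(M_h)$. Among the candidates that appear in
it, let $M(k)$ be the number with level $k$. These candidates are $\cF_k$-measurable, and
whether they pass is $\cF_{k+1}$-measurable. Their cross-sections are nested, say
$R_1\supset\cdots\supset R_{M(k)}$. Their values of $v_j$ differ by at least $2d$, so
$|R_{a+1}|\leq|R_a|/2$. Put $R_{M(k)+1}=\emptyset$.

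Condition on $\cF_k$ and suppose that $\Omega_k$ holds. Whether the $a$th candidate passes
depends only on the indicators $\eta_l$ in $J_k\times R_a$. We reveal these indicators from
the innermost cross-section outward. Given those in $J_k\times R_{a+1}$, the sum in
Equation~\eqref{eq:pass} is a constant plus
\[
\sum_{X_l\in J_k\times(R_a\setminus R_{a+1})}(Y_l-\bar Y_\cS)\,\eta_l .
\]
The terms are independent and bounded by $2\log n$, and their total variance is at least
$cm$ by Lemma~\ref{l:var}. By the Berry--Esseen theorem, the conditional probability of
passing is at most
\[
\Pr\{\mathcal N(0,1)^2\leq2C_2G/c\}+C\,m^{-1/2}\log n\leq1-c_1
\]
for a constant $c_1>0$. All the candidates at level $k$ thus pass with conditional
probability at most $(1-c_1)^{M(k)}$. Taking conditional expectations successively in $k$
gives
\[
\E\prod_k\Bigl[(1-c_1)^{-M(k)}\,\one_{\Omega_k}\,
\one\{\text{all candidates at level $k$ pass}\}\Bigr]\leq1 .
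\]
On the event in Equation~\eqref{eq:event}, we have $\sum_kM(k)=M$. The intersection of this
event with $\bigcap_k\Omega_k$ therefore has probability at most $(1-c_1)^M$.

The number of choices of the coordinate, the side, the residue class, $\mathcal H$ and
$(M_h)$ is at most $C\exp\{C\epsilon'\log(1/\epsilon')N\}$. For small $\epsilon'$, this is
at most $C(1-c_1)^{-M/2}$. Since $M\geq\epsilon N/(4d)$, a union bound completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{app:main}

\begin{proof}
Because $P$ has a bounded density, it suffices to consider a uniformly distributed point
$x$. Take the coordinate $i$ and the family of cells from Proposition~\ref{p:quiet}. The
pairs $(Q,z_i(Q))$ are tests for coordinate $i$ with at least $\epsilon_0N$ types. By
Proposition~\ref{p:compete}, $w_i$ takes at least $\epsilon_1N$ values on the family, for a
constant $\epsilon_1\in(0,1]$.

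Now let $j\neq i$. The pairs $(Q,w_j(Q))$ are tests for coordinate $j$, because
\[
w_j+v_j=w_i+v_i\leq z_i+v_i\leq(1-\gamma)N .
\]
The cells are nested, and $v_j$ increases strictly whenever $w_i$ does. These tests thus
have at least $\epsilon_1N$ types. A second application of Proposition~\ref{p:compete}
shows that $w_j$ takes at least $\epsilon_2N$ values on the family.

The smallest cell in the family therefore has $w_j\geq\min(\epsilon_1,\epsilon_2)N-1$ for
every $j$, which gives the bound on its diameter. It also has $\sum_jw_j\leq(1-\gamma)N$,
which gives the bound on its volume.
\end{proof}

\section{Proof of Theorem~\ref{thm:risk}}
\label{app:risk}

\begin{proof}
Call a cell {\it local} if it satisfies the two bounds of Theorem~\ref{thm:main}. By
Markov's inequality, with probability at least $1-Cn^{-c}$ the local cells cover a set of
$P$-measure at least $1-n^{-c}$. Conditional on the covariates, rectangles determine at
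most $n^{2d}+1$ subsets of the sample. Let $\bar f_B$ be the sample mean of $f(X_l)$ in
$B$. Sub-Gaussian concentration shows that, with probability at least $1-C/n$, all
rectangles $B$ satisfy
\begin{equation}\label{eq:subg}
\Bigl(\sum_{X_l\in B}\varepsilon_l\Bigr)^2\leq C\,\#B\log n,\qquad
\Bigl[\sum_{X_l\in B}\varepsilon_l\{f(X_l)-\bar f_B\}\Bigr]^2
\leq C\log n\sum_{X_l\in B}\{f(X_l)-\bar f_B\}^2 .
\end{equation}
We work on these events and on those of Lemma~\ref{l:reg} for $1$, $f$ and $f^2$, suitably
rescaled.

For part~(a), let $B$ be the leaf containing $x$. Equation~\eqref{eq:subg} gives
\[
|\widehat f_{\cT_n}(x)-f(x)|\leq C(q_n^{-1}\log n)^{1/2}+C\operatorname{diam}(B)^\beta .
\]
The diameter is at most $Cn^{-c}$ outside a set of measure $n^{-c}$, and integrating proves
the claim.

For part~(b), we first construct a good subtree. The maximal local cells are disjoint, and
there are at most $Cn^{1-\gamma}$ of them. Summing the bound of Lemma~\ref{l:reg} over
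these cells shows that at most $Cn^{1-c}$ observations lie outside them. Let $\cT^*$ be the
smallest pruned subtree that has all of them as leaves. Each of its other leaves contains
an observation outside the local cells, so $|\cT^*|\leq Cn^{1-c}$. For any subtree $\cT$,
define
\[
a(\cT)=\sum_{\text{leaves }B}\ \sum_{X_l\in B}\{f(X_l)-\bar f_B\}^2 .
\]
Since $f$ is bounded and H\"older, $a(\cT^*)\leq Cn^{1-c}$.

The remainder is a standard oracle argument (see, e.g., Gey and N\'ed\'elec, 2005).
Expanding the residual sum of squares within each leaf and using
Equation~\eqref{eq:subg}, we obtain
\[
\Bigl|{\rm RSS}(\cT)-\sum_l\varepsilon_l^2-a(\cT)\Bigr|\leq\tfrac12a(\cT)+C_1|\cT|\log n
\]
for every $\cT$. If $\alpha\geq2C_1\log n$, comparing $\cT_\alpha$ with $\cT^*$ gives
\[
a(\cT_\alpha)+\alpha|\cT_\alpha|\leq3a(\cT^*)+3\alpha|\cT^*|\leq C\alpha n^{1-c}.
\]
Hence $|\cT_\alpha|\leq Cn^{1-c}$ and
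\[
\sum_l\{\widehat f_{\cT_\alpha}(X_l)-f(X_l)\}^2
\leq a(\cT_\alpha)+C|\cT_\alpha|\log n\leq C\alpha n^{1-c}.
\]
Finally, the fitted value in each leaf is at most $\log n$ in absolute value. We expand the
square in each leaf and apply Lemma~\ref{l:reg}. The sum on the left then differs from
$n\int(\widehat f_{\cT_\alpha}-f)^2\,dP$ by at most
$C(\log n)^6(|\cT_\alpha|+\sqrt{n|\cT_\alpha|})$. Reducing $c$ completes the proof.
\end{proof}

\section{Proof of Proposition~\ref{p:fail}}
\label{app:fail}

\begin{proof}
Put $\tau_n=q_n/n$ and $a_n=\max[\tau_n^{1/2},\{(\log n)^8/q_n\}^{1/4}]$. For the H\"older
statement, use $a_n=\tau_n^\beta$ instead. In both cases,
\[
a_n\to0,\qquad a_n/\tau_n\to\infty,\qquad a_n^2q_n/(\log n)^8\to\infty .
\]
Choose an infinite set $\mathcal M$ of integers that is sparse enough that, as
$n\to\infty$ in $\mathcal M$,
\[
\sum_{n'\in\mathcal M,\,n'>n}a_{n'}=o(a_n),\qquad
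\sum_{n'\in\mathcal M,\,n'<n}a_{n'}/\tau_{n'}=o(a_n/\tau_n).
\]
Define $f_1(y)=\sum_{n\in\mathcal M}a_n\sin(2\pi y/\tau_n)$. This function is continuous.
When $a_n=\tau_n^\beta$, splitting the series at $\tau_n\approx|y-y'|$ shows that it is
$\beta$-H\"older.

Let $n\in\mathcal M$, and suppose that the sample is regular. The proof of
Lemma~\ref{l:reg} does not use smoothness, so this event has probability tending to one.
Consider a cell $Q=I\times[0,1]^{d-1}$ with $|I|\geq8\tau_n$. A cut in any coordinate other
than the first leaves the same population mean in both children. By regularity, the gain of
such an admissible cut is at most $C(\log n)^8$.

In the first coordinate, choose three consecutive zeros of $\sin(2\pi y/\tau_n)$ at
distances between $2\tau_n$ and $4\tau_n$ from the left end of $I$. The three cuts are
admissible, and their left children have at most $5q_n$ observations. Let $B'$ and $B''$ be
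the two slabs between them. The term of $f_1$ with period $\tau_n$ has opposite signs on
these slabs, and by the choice of $\mathcal M$ the other terms are negligible. Thus,
\[
\Bigl|\sum_{X_l\in B'}(Y_l-\bar Y_Q)-\sum_{X_l\in B''}(Y_l-\bar Y_Q)\Bigr|
=\{2/\pi+o(1)\}\,a_nq_n+O\{(\log n)^4\sqrt{q_n}\}.
\]
The left side is a second difference of the sums in Equation~\eqref{eq:gain} for the three
cuts. One of these cuts therefore has gain at least $ca_n^2q_n$, which exceeds
$C(\log n)^8$. It follows that $Q$ is split in the first coordinate.

The tree thus divides the cube into slabs of width less than $8\tau_n$ before it cuts any
other coordinate. Each slab has fewer than $9q_n$ observations and hence at most eight
leaves. When all coordinates except $(x_2,x_3)$ are fixed, the estimator takes at most
eight values, while $f$ equals $g$ plus a constant. The law of $g(X)$ has no atoms, so the
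mean squared error of any such approximation is bounded below by a positive constant.
\end{proof}

\end{document}
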